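\documentclass[11pt]{article}
\usepackage{times,amsfonts,amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cls}[2]{\mathsf{#1}_{#2}}

\begin{document}

\title{Separating the read-$k$-times hierarchy up to $k=\Omega(\log^2 n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We separate read-$(k+1)$-times from read-$k$-times branching programs for
every $k\le c\log^2 n$, where $c>0$ is an absolute constant. Our function is
explicit and has an oblivious read-$(k+1)$-times program of width 6, while
its nondeterministic and randomized read-$k$-times programs have size
$\exp(n/2^{O(\sqrt k)})$. The separation of Thathachar~\cite{tha} applies
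only to $k=O(\sqrt{\log n})$, and its exponent is $O(n^{1/(k+1)})$.
\end{abstract}

\section{Introduction}

A branching program is a directed acyclic graph whose nodes query the
variables of an input. The input determines a path through the graph, and the
last node of the path gives the output. The length of the path measures time
and the logarithm of the number of nodes measures space, which makes this the
standard model for time-space tradeoffs. A program is (syntactic)
\emph{read-$k$-times} if no path in the graph queries a variable more than $k$
times. The order of the queries is unrestricted and may depend on the input.
Wegener's book~\cite{weg} surveys the model and its variants.

Let $\cls{P}{k}$, $\cls{NP}{k}$, $\cls{coNP}{k}$ and $\cls{BPP}{k}$ be the
classes of functions with deterministic, nondeterministic, co-nondeterministic
and bounded-error randomized read-$k$-times programs of polynomial size. Here
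$k$ may grow with the input length $n$. The \emph{hierarchy problem} asks for
which $k$ one additional reading makes these classes larger.

Exponential lower bounds for read-$k$-times programs, with $k$ up to about
$\log n$, go back to Okol'nishnikova~\cite{oko93} and to Borodin, Razborov and
Smolensky~\cite{brs}. The latter paper also separates one reading from two.
Okol'nishnikova~\cite{oko97} separated $k$ readings from $O(k\log k)$.
Thathachar~\cite{tha} then separated consecutive levels, with functions in
$\cls{P}{k+1}$ whose nondeterministic read-$k$-times programs have size
\[
\exp\big(\Omega(n^{1/(k+1)}\,4^{-k}k^{-4})\big).
\]
He also obtained a lower bound for randomized programs of sufficiently small
error. These bounds become trivial at $k=\Theta(\sqrt{\log n})$, and to our
knowledge the problem has remained open beyond that point. Much longer
hierarchies are known if all readings must follow the same order of the
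variables~\cite{bssw,kha}. Hierarchies in which a budget of rereads grows by a
constant factor are the subject of~\cite{reread}. We prove the following.

\begin{theorem}[Main Theorem]
\label{main-thm}
There is a constant $C$ such that, for all $k\ge1$ and all
$n\ge 2^{C\sqrt k}$, some explicit Boolean function $F$ on $n$ bits has these
properties.
\begin{itemize}
\item[(i)] $F$ has a deterministic oblivious read-$(k+1)$-times program of
width $6$.
\item[(ii)] Every nondeterministic read-$k$-times program for $F$ or for
$\neg F$ has size at least $\exp(n/2^{C\sqrt k})$. So does every randomized
read-$k$-times program for $F$ with error at most
$1/2-\exp(-n/2^{C\sqrt k})$.
\end{itemize}
In particular,
$\cls{P}{k+1}\not\subseteq\cls{NP}{k}\cup\cls{coNP}{k}\cup\cls{BPP}{k}$ for all
$k\le(\log n)^2/(4C^2)$.
\end{theorem}

For fixed $k$ the lower bound is $2^{\Omega(n)}$. This is optimal up to the
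constant in the exponent, as every function has a read-once program of size
$O(2^n)$. The range of $k$ matches that of the $\Omega(n\log^2n)$ length bound
of Babai, Nisan and Szegedy~\cite{bns} for oblivious programs. For
$k=\omega(\log^2 n)$ we know of no superpolynomial lower bound for any
function in $\mathsf{P}$, even against oblivious read-$k$-times programs.

Over larger alphabets our method needs no restriction on how the queries are
distributed among the variables. For fixed $k$ and $\eta>0$, and an alphabet
of constant size, we give a function that is computable in time $(k+1)n$ and
logarithmic space, but needs linear space in nondeterministic time
$(1-\eta)(k+1)n$. This is Theorem~\ref{time-thm}.

There are two obstacles to extending the earlier separation. The first lies in
the function. Thathachar places the variables on a $(k+1)$-dimensional grid,
multiplies them along each axis-parallel hyperplane, and adds up the products.
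One reading per direction suffices. However, there are only $(k+1)n^{1/(k+1)}$
hyperplanes, and a program with that many bits of memory can maintain all the
products during a single reading. The second obstacle lies in the method. It
divides a computation between two players, and then only about a $2^{-k}$
fraction of the variables is hidden from each of them. Nothing is left once
$k$ exceeds $\log n$.

A way around the second obstacle is known from the work of Babai, Nisan and
Szegedy~\cite{bns} and of Beame and Vee~\cite{bv}. One divides the computation
among about $\sqrt k$ players in the number-on-forehead model. Those arguments
use functions that are hard for essentially any choice of large foreheads, and
so they cannot tell $k$ readings from $k+1$. A function for the hierarchy
problem must be easy for the foreheads that arise from its own
read-$(k+1)$-times program. We therefore need a property of $k$ readings that
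fails for $k+1$, and that survives the passage to many players.

We keep the sum of products, but take the products over the blocks of $k+1$
partitions of the variables. The blocks are small, and every two of the
partitions overlap like the two sides of an expander. Cut a computation into
short segments, and say that a segment is \emph{heavy} for a block if it reads
a noticeable part of that block. By expansion, it is rare for one segment to
be heavy for two blocks through the same variable. A variable lies in $k+1$
blocks and is read in at most $k$ segments. Thus a typical variable lies in a
block for which none of its segments is heavy. From this we obtain many blocks
containing a large number of variables, no two of which are read in a common
segment. If the segments are dealt to the players at random, these variables
behave independently, and the block gets a variable on every forehead. The
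players are then left with a generalized inner product.

\section{Definitions and Notation}

\subsection{Branching Programs}

Let $D$ be a finite alphabet and let $V$ be a set of $n$ variables. A
\emph{branching program} on $D^V$ is a directed acyclic multigraph with a
source, an accepting sink and a rejecting sink. Each node other than the sinks
is a query node or a choice node. A \emph{query node} is labelled with a
variable and has one outgoing edge for each symbol of $D$. A \emph{choice
node} has two unlabelled outgoing edges. The \emph{size} is the number of
nodes, and the \emph{space} is the logarithm of the size. A path is
\emph{consistent} with $x\in D^V$ if it leaves every query node along the edge
specified by $x$. It is \emph{accepting} if it runs from the source to the
accepting sink.

A \emph{deterministic} program has no choice nodes. A \emph{nondeterministic}
program accepts $x$ if some accepting path is consistent with $x$. It runs in
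\emph{time $T$} if every accepted input has such a path with at most $T$
queries. A \emph{randomized} program tosses a fresh fair coin at each choice
node, and its error is the largest probability, over all inputs, of a wrong
answer.

A program is \emph{read-$k$-times} if every path from the source, consistent
or not, queries each variable at most $k$ times. A deterministic program is
\emph{oblivious} if its nodes are arranged in levels, each edge goes to the
next level, and all query nodes on a level have the same label. Its
\emph{width} is the size of its largest level.

\subsection{Notation}

Logarithms are binary, and expectations are over uniform distributions. Our
construction depends on an integer $k\ge1$ and a real number $0<\eta\le1$. For
the Main Theorem, $\eta=1$. Set
\[
p=\lceil\sqrt k\rceil+1,\qquad M=2p^24^p,\qquad
\rho=\frac{\eta}{4(k+1)},\qquad \theta=\frac{\rho}{2kM},\qquad
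\gamma=\frac{\theta^2}{4k^3}.
\]
The number of players will be $p$, the threshold for heaviness will be
$\theta$, and a segment will read at most $\gamma n$ variables. Let $t$ be the
least integer with $(25/32)^t\le\gamma$, and put
\[
q=8^t,\qquad \Delta=q^2.
\]
Since $32/25\le 8\le(32/25)^9$, we have $1/\gamma\le q\le8\gamma^{-9}$. It
follows that
\begin{equation}
\label{delta-eq}
\Delta\le\big(2^{\sqrt k}/\eta\big)^{C_0}
\end{equation}
for an absolute constant $C_0$. We also have $q\ge1/\gamma\ge1024k^3M^2$, and
we will use without comment that each of $1/\gamma$, $4(k+1)$, $4^p$ and
$16p2^p$ is at most $q$.

Except when we pad the input at the end of Section~\ref{results-sec}, we
assume that
\[
n=m^2\Delta \ \text{ for an integer } m, \qquad n\ge\Delta^6,
\]
and we write $L=\lceil n/\Delta^3\rceil$.

\subsection{Blocks and the Separating Function}

For every $m$, the Margulis--Gabber--Galil graph is an explicit undirected
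8-regular multigraph on $Z=\mathbb{Z}_m^2$. On the vectors orthogonal to the
all-ones vector, its adjacency matrix has norm at most $5\sqrt2$
(see~\cite{gg} and \cite[Theorem~8.2]{hlw}). Its $t$-th power is $q$-regular.
List the neighbours of $z\in Z$ in this power, with multiplicity, as
$\Gamma(z,a)$ for $a\in\F_q$.

The variables are indexed by $V=Z\times\F_q\times\F_q$, so that $|V|=n$. Fix
distinct $\alpha_0,\dots,\alpha_k\in\F_q$ and define $\pi_i:V\to Z$ by
\[
\pi_i(z,a,a')=\Gamma(z,a+\alpha_ia'),\qquad 0\le i\le k.
\]
Let $\cP_i$ be the partition of $V$ into the fibres of $\pi_i$. We call these
fibres \emph{blocks}, and regard blocks of different partitions as different
blocks. Every vertex equals $\Gamma(z,a)$ for exactly $q$ pairs $(z,a)$, so
every block has $q^2=\Delta$ elements.

Let $\K$ be a field with $Q\ge3$ elements, and take $D=\K\setminus\{0\}$ as
the alphabet. For $x\in D^V$, define
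\[
\Phi(x)=\sum_{i=0}^k\ \sum_{B\in\cP_i}\ \prod_{v\in B}x_v\ \in\K .
\]
Let $F(x)=1$ if $\Phi(x)=0$, and let $F(x)=0$ otherwise. This is the sum of
products of~\cite{tha}, with our blocks in place of hyperplanes. When $Q=3$
the alphabet is $\{1,-1\}$, and $F$ is a Boolean function on $n$ bits that can
be evaluated in time polynomial in $n$, uniformly in $k$.

\subsection{Set Families and Arrays}

Let $\cX=(X_1,\dots,X_r)$ be a sequence of subsets of $V$, possibly with
$r=0$. The \emph{trace} of a variable $v$ is $\tr(v)=\{j:v\in X_j\}$. Let
$V_0$ be the set of variables whose trace has at most $k$ elements. We call
$\cX$ \emph{admissible} if $|V_0|\ge\eta n$ and $|X_j|\le\gamma n$ for all
$j$. An \emph{admissible product} is a function $R=g_1\cdots g_r$, where
$g_j:D^V\to[0,1]$ depends only on the variables in $X_j$, for some admissible
$\cX$. The constant function 1 is an admissible product.

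We say that $j$ is \emph{heavy} for a block $B$ if
$|X_j\cap V_0\cap B|>\theta\Delta$. A variable $v$ is \emph{$i$-light} if
$v\in V_0$ and no $j\in\tr(v)$ is heavy for the block of $\cP_i$ containing
$v$.

An \emph{array} is a table of distinct variables with $L$ rows and $p$
columns. It is \emph{clean} if there are blocks $B_1,\dots,B_L$ such that
$B_\ell$ meets the array exactly in row $\ell$, and every other block meets
the array in at most one variable. A \emph{cylinder product} for an array is a
function $R=R_1\cdots R_p$, where $R_c:D^V\to[0,1]$ does not depend on the
variables in column $c$. One should think of column $c$ as the forehead of
player $c$.

\section{Statement of Results}
\label{results-sec}

All the lower bounds in the Main Theorem come from one correlation bound.
Write $\omega=e^{2\pi\mathrm{i}/3}$.

\begin{theorem}
\label{corr-thm}
Let $Q=3$. Every admissible product $R$ satisfies
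$\big|\E_x[\omega^{\Phi(x)}R(x)]\big|\le\exp(-n/\Delta^4)$.
\end{theorem}

Our second result concerns programs that are restricted only in their total
time.

\begin{theorem}
\label{time-thm}
Let $b=\log(Q-1)$ and suppose that $b\ge\Delta$. Then $F$ has a deterministic
oblivious program with time $(k+1)n$ and space $2b+O(\log n)$. Every
nondeterministic program for $F$ with time $(1-\eta)(k+1)n$ has space at least
$bn/\Delta^6$.
\end{theorem}

The input in Theorem~\ref{time-thm} is $bn$ bits long. For fixed $k$ and
$\eta$, a program that saves an $\eta$ fraction of the time must therefore
have room for a constant fraction of its input.

The next lemma connects programs with admissible products. It is the
decomposition of Borodin, Razborov and Smolensky~\cite{brs}, which
Sauerhoff~\cite{sau} adapted to randomized programs. We prove the version we
need in Section~\ref{lemmas-sec}.

\begin{lemma}[Decomposition Lemma]
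\label{decomp-lem}
Let $|D|=2$. The acceptance probability of a randomized read-$k$-times program
of size $s$ is a sum of at most $(3s)^\Delta$ admissible products. The
function computed by a nondeterministic read-$k$-times program of size $s$ is
an OR of at most $(3s)^\Delta$ admissible products with values in $\{0,1\}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main-thm}, assuming
Theorem~\ref{corr-thm} and Lemma~\ref{decomp-lem}]
Take $Q=3$ and $\eta=1$. To compute $F$, make one pass over the variables for
each partition, reading its blocks one after another. Remember the sum of the
finished products, which lies in $\K$, and the current partial product, which
lies in $D$. This program is oblivious, reads every variable $k+1$ times, and
has width at most $Q(Q-1)=6$.

For the lower bounds, consider a read-$k$-times program of size $s$. Put
$N=(3s)^\Delta$ and $\epsilon=\exp(-n/\Delta^4)$. Because
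$F-\frac13=\frac23\,\mathrm{Re}\,\omega^\Phi$, Theorem~\ref{corr-thm} gives
\begin{equation}
\label{bias-eq}
\big|\E[(F-\tfrac13)R]\big|\le\tfrac23\,\epsilon
\end{equation}
for every admissible product $R$.

Suppose first that the program is nondeterministic and computes $F$ or
$\neg F$. By (\ref{bias-eq}) with $R=1$, it accepts at least a $1/3-\epsilon$
fraction of the inputs. The function $F$ is constant on the support of each
product $R$ supplied by Lemma~\ref{decomp-lem}, so (\ref{bias-eq}) gives
$\E[R]\le2\epsilon$. Hence $1/3-\epsilon\le2N\epsilon$, and
$N\epsilon\ge1/9$.

Suppose next that the program is randomized, with acceptance probability
$A(x)$ and error at most $1/2-\delta$, where $\delta\ge\exp(-n/\Delta^6)$.
Then $(F-\frac13)(A-\frac12)\ge\delta/3$ at every input. By
Lemma~\ref{decomp-lem} and (\ref{bias-eq}),
\[
\delta/3\le\E\big[(F-\tfrac13)(A-\tfrac12)\big]
\le(N+\tfrac12)\cdot\tfrac23\,\epsilon\le N\epsilon .
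\]

In both cases $(3s)^\Delta\ge\frac19\exp(n/(2\Delta^4))$. As $n\ge\Delta^6$
and $\Delta\ge64$, this implies
\[
s\ge\tfrac1{27}\exp\big(n/(2\Delta^5)\big)\ge\exp(n/\Delta^6).
\]

It remains to allow all input lengths. By (\ref{delta-eq}) we can choose $C$
so that $2^{C\sqrt k}\ge4\Delta^6$ for every $k$. Given a length
$n'\ge2^{C\sqrt k}$, let $n\le n'$ be the largest number of the form
$m^2\Delta$. Then $n\ge n'/4\ge\Delta^6$ and
$n/\Delta^6\ge n'/2^{C\sqrt k}$. Add $n'-n$ variables on which $F$ does not
depend. Fixing them increases neither the size of a program nor its number of
readings, so the theorem holds for length $n'$.
\end{proof}

\section{Proof of Main Result}

We assign segments to players at random and finish with the Cauchy--Schwarz
inequality, following the multiparty approach to branching programs
of~\cite{bns,bv}. The new ingredients are the choice of blocks and
Lemmas~\ref{light-lem} and~\ref{array-lem}, which find a hard instance for the
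players whenever the number of readings is at most $k$.

The size of the blocks is what determines the range of $k$. We ask only that
every \emph{two} partitions mix, with error $2^{-O(\sqrt k)}$, and this can be
arranged with blocks of size $2^{O(\sqrt k)}$. In a grid, all $k+1$ partitions
are jointly independent, which already forces $n\ge2^{k+1}$.

\subsection{Overview of Proof}

Fix an admissible family $\cX$. We want to colour its sets with $p$ colours,
and to find a clean array whose column $c$ is disjoint from all sets of colour
$c$. Grouping the factors of an admissible product by colour then turns it
into a cylinder product for this array.

Lemma~\ref{mix-lem} records the mixing property of the partitions.
Lemma~\ref{light-lem} deduces that, for some $i$, many variables are
$i$-light. This is the only step that depends on there being more partitions
than readings. In Lemma~\ref{array-lem} we choose, in each of many blocks of
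$\cP_i$, a set of $M$ light variables with disjoint traces. After a random
colouring, such a set is likely to contain a row for the array. We then discard
rows until no block meets two of them.

Once the variables outside a clean array are fixed, $\Phi$ becomes a sum of
$L$ products on disjoint sets of $p$ variables, plus terms of degree at most
one. Lemma~\ref{clean-lem} bounds the correlation of such a function with a
cylinder product. Hiding a variable from one player costs a factor of at most
$4^{k/p}$, and the Cauchy--Schwarz argument costs a factor of $4^p$ in the
exponent. Our choice of $p$ balances the two.

\subsection{Proof of Theorems~\ref{corr-thm} and~\ref{time-thm}}

We start from the inequality behind the discrepancy bounds of Babai, Nisan and
Szegedy~\cite{bns}; see also~\cite{ct,raz}. We state it for additive
characters.

\begin{lemma}[The BNS inequality]
\label{bns-lem}
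Let $Y=Y_1\times\dots\times Y_p$ be a product of finite sets, let $P:Y\to\K$,
and let $\psi$ be an additive character of $\K$. For $1\le c\le p$, let
$G_c:Y\to\mathbb{C}$ be independent of coordinate $c$, with $|G_c|\le1$. Then
\[
\bigg|\E_y\Big[\psi(P(y))\prod_{c=1}^pG_c(y)\Big]\bigg|^{2^p}
\le
\E_{y^0,y^1\in Y}\bigg[\psi\Big(\sum_{u\in\{0,1\}^p}(-1)^{u_1+\dots+u_p}
P(y_1^{u_1},\dots,y_p^{u_p})\Big)\bigg].
\]
\end{lemma}

The next four lemmas carry out the plan above.

\begin{lemma}
\label{mix-lem}
Let $i\ne i'$. If $A$ is a union of blocks of $\cP_i$ and $A'$ is a union of
blocks of $\cP_{i'}$, then
\[
|A\cap A'|\le\frac{|A||A'|}{n}+\gamma\sqrt{|A||A'|}.
\]
In particular, two blocks of different partitions share at most
$\theta\Delta$ variables.
\end{lemma}

\begin{lemma}
\label{light-lem}
For every admissible family there is an $i$ such that at least $2\rho n$
variables are $i$-light.
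\end{lemma}

\begin{lemma}
\label{array-lem}
For every admissible family $(X_1,\dots,X_r)$ there are a colouring
$\chi:\{1,\dots,r\}\to\{1,\dots,p\}$ and a clean array such that, for all $j$,
the set $X_j$ is disjoint from column $\chi(j)$.
\end{lemma}

\begin{lemma}
\label{clean-lem}
Let $\psi$ be a nontrivial additive character of $\K$, and let $R$ be a
cylinder product for a clean array. Then
\[
\big|\E_x[\psi(\Phi(x))R(x)]\big|
\le\bigg(1-\Big(1-\frac1{Q-1}\Big)^p\bigg)^{L/2^p}.
\]
\end{lemma}

We postpone their proofs to Section~\ref{lemmas-sec} and first derive the two
theorems.

\begin{proof}[Proof of Theorem~\ref{corr-thm}]
Let $R=g_1\cdots g_r$, and apply Lemma~\ref{array-lem} to the underlying
family. The function $R_c=\prod_{j:\chi(j)=c}g_j$ does not depend on column
$c$, so $R$ is a cylinder product for a clean array. By Lemma~\ref{clean-lem}
with $Q=3$,
\[
\big|\E[\omega^\Phi R]\big|\le(1-2^{-p})^{L/2^p}\le\exp(-L/4^p)
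\le\exp(-n/\Delta^4).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{time-thm}]
The oblivious program from Section~\ref{results-sec} works over any field. It
makes $(k+1)n$ queries and has width at most $Q(Q-1)$, which gives the upper
bound.

Consider a nondeterministic program for $F$ with size $s$ and time
$(1-\eta)(k+1)n$. For each accepted input $x$, fix a consistent accepting path
within this time bound. Cut the path into $\Delta$ consecutive segments, some
possibly empty, each making at most $\gamma n$ queries. This is possible
because $\Delta\lfloor\gamma n\rfloor\ge\Delta\gamma n/2\ge(k+1)n$. Let $X_j$
be the set of variables queried in segment $j$. At most $(1-\eta)n$ variables
are queried $k+1$ or more times, so $(X_1,\dots,X_\Delta)$ is admissible.
Apply Lemma~\ref{array-lem}.

The \emph{type} of $x$ consists of the last nodes of the segments, the
colouring, and the $p$ columns of the array, regarded as sets. Since
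$L\ge n/\Delta^3$, the number of types is at most
\[
(sp)^\Delta\binom nL^p\le(sp)^\Delta(e\Delta^3)^{pL}
\le(sp)^\Delta\Delta^{4pL}=:N.
\]
Fix a type that occurs. Let $g_j(x')=1$ if the two ends of segment $j$ are
joined by a path that is consistent with $x'$ and queries no variable of
column $\chi(j)$ before its last node. Let $g_j(x')=0$ otherwise. Then
$R=\prod_jg_j$ is a cylinder product for a clean array, and it equals 1 on all
inputs of this type. The program accepts every input on which $R=1$, so
$\Phi=0$ on those inputs. Lemma~\ref{clean-lem} now gives
\[
\E[R]=\E[\psi(\Phi)R]\le\epsilon,\qquad\text{where }
\epsilon=(p/2^b)^{L/2^p}.
\]
Summing over the types, $\E[F]\le N\epsilon$.

A clean array exists by Lemma~\ref{array-lem}, so Lemma~\ref{clean-lem} also
applies to $R=1$. Since $F=\frac1Q\sum_\psi\psi(\Phi)$, where the sum is over
all additive characters, we get $\E[F]\ge1/Q-\epsilon$. Hence
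$1/Q\le2N\epsilon$.

We have $b\ge\Delta\ge16p2^p\log\Delta$. Therefore
$\epsilon\le2^{-bL/2^{p+1}}$ and $\Delta^{4pL}\le2^{bL/2^{p+2}}$. Taking
logarithms, and using $\log Q\le b+1$,
\[
\Delta\log(sp)\ge\frac{bL}{2^{p+2}}-b-2\ge\frac{bn}{\Delta^4}-b-2 .
\]
It follows that $\log s\ge bn/\Delta^5-b\ge bn/\Delta^6$.
\end{proof}

\section{Proofs of Lemmas}
\label{lemmas-sec}

\begin{proof}[Proof of Lemma~\ref{decomp-lem}]
For nodes $u$ and $w$, let $X(u,w)$ be the set of variables that are queried
on at least one path from $u$ to $w$, not counting a query at $w$ itself. If
$w'$ is reachable from $w$, then $X(u,w)\subseteq X(u,w')$.

We cut each accepting path as follows. Let $u_1$ be the source. Given $u_j$,
let $w_j$ be the last node $w$ of the path, from $u_j$ on, with
$|X(u_j,w)|\le\gamma n/2$. If $w_j$ is the accepting sink, put $r=j$ and
$u_{r+1}=w_r$, and stop. Otherwise let $e_j$ be the edge by which the path
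leaves $w_j$, and let $u_{j+1}$ be its head. The \emph{signature} of the path
is $(e_1,\dots,e_{r-1})$. It determines all the $u_j$ and $w_j$.

A variable lies in at most $k$ of the sets $X(u_j,u_{j+1})$. If it lay in
more, we could concatenate paths from $u_j$ to $u_{j+1}$ to obtain a path from
the source that queries it $k+1$ times. For $j<r$ these sets have more than
$\gamma n/2$ elements, so $r-1\le2k/\gamma\le\Delta$. The program has at most
$2s$ edges, and hence at most $(2s+1)^\Delta\le(3s)^\Delta$ signatures.

Fix a signature that occurs. Choose any path from $u_j$ to $w_j$ for each $j$,
and join these paths by the edges $e_j$. The result has the same signature.
Indeed, every node $w$ of the $j$-th piece has
$X(u_j,w)\subseteq X(u_j,w_j)$, and every later node $w$ has
$X(u_j,w)\supseteq X(u_j,u_{j+1})$. So the paths with this signature are
exactly these concatenations.

On input $x$, give weight $1/2$ to each edge leaving a choice node. Give an
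edge leaving a query node weight 1 if it is consistent with $x$, and weight 0
if not. The weight of a path is the product of the weights of its edges. Let
$g_j(x)$ be the total weight of the paths from $u_j$ to $w_j$, multiplied by
the weight of $e_j$ when $j<r$. This is a probability, so it lies in $[0,1]$.
The total weight of the paths with our signature is $g_1(x)\cdots g_r(x)$.

The factor $g_j$ depends only on the set $X_j$ that consists of $X(u_j,w_j)$
and the variable queried at $w_j$, if there is one. We have
$|X_j|\le\gamma n/2+1\le\gamma n$ and $X_j\subseteq X(u_j,u_{j+1})$. Thus
every trace has at most $k$ elements, and $g_1\cdots g_r$ is an admissible
product. Summing over the signatures proves the first statement. For the
second, replace each $g_j$ by the indicator function of $g_j>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{bns-lem}]
We use induction on $p$. For $p=1$, the function $G_1$ is constant and the
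right side equals $|\E[\psi(P)]|^2$. For $p>1$, write $y=(y',y_p)$. Since
$G_p$ depends only on $y'$, the Cauchy--Schwarz inequality gives
\[
\Big|\E_y\Big[\psi(P)\prod_{c\le p}G_c\Big]\Big|^2
\le\E_{y'}\Big|\E_{y_p}\Big[\psi(P)\prod_{c<p}G_c\Big]\Big|^2
=\E_{y_p^0,y_p^1}\E_{y'}\Big[\psi(P'(y'))\prod_{c<p}G'_c(y')\Big],
\]
where $P'(y')=P(y',y_p^0)-P(y',y_p^1)$ and
$G'_c(y')=G_c(y',y_p^0)\overline{G_c(y',y_p^1)}$. Raise both sides to the
power $2^{p-1}$. By Jensen's inequality, the right side is then at most the
average, over $(y_p^0,y_p^1)$, of the $2^{p-1}$-th power of the absolute value
of the inner expectation. Apply the induction hypothesis for each such pair.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{mix-lem}]
Write $A=\pi_i^{-1}(U)$ and $A'=\pi_{i'}^{-1}(U')$, so that $|A|=\Delta|U|$
and $|A'|=\Delta|U'|$. Let $W$ be the adjacency matrix of our $q$-regular
graph, divided by $q$. It is symmetric and fixes the all-ones vector. On the
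orthogonal complement of that vector, $W^2$ has norm at most
$(5\sqrt2/8)^{2t}=(25/32)^t\le\gamma$. The map
$(a,a')\mapsto(a+\alpha_ia',a+\alpha_{i'}a')$ is a bijection of $\F_q^2$.
Therefore
\[
|A\cap A'|=\Delta\sum_{z\in Z}(W1_U)(z)\,(W1_{U'})(z)
=\Delta\,\langle1_U,W^21_{U'}\rangle
\le\Delta\Big(\frac{|U||U'|}{m^2}+\gamma\sqrt{|U||U'|}\Big),
\]
which is the stated bound. For two single blocks it equals
$(\Delta/n+\gamma)\Delta\le2\gamma\Delta\le\theta\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{light-lem}]
Let $n_j=|X_j\cap V_0|$. Then $n_j\le\gamma n$ and $\sum_jn_j\le k|V_0|$. Let
$A_{ij}$ be the union of the blocks of $\cP_i$ for which $j$ is heavy. These
blocks are disjoint, and each contains more than $\theta\Delta$ elements of
$X_j\cap V_0$. Hence $|A_{ij}|\le n_j/\theta$. For $i\ne i'$,
Lemma~\ref{mix-lem} gives
\[
|A_{ij}\cap A_{i'j}|\le\frac{n_j^2}{\theta^2n}+\frac{\gamma n_j}{\theta}
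\le\frac{2\gamma}{\theta^2}\,n_j=\frac{n_j}{2k^3}.
\]

Suppose that $v\in V_0$ is not $i$-light for any $i$. Then for each of the
$k+1$ values of $i$ there is a $j\in\tr(v)$ with $v\in A_{ij}$. The trace has
at most $k$ elements, so the same $j$ occurs for two values $i<i'$, and
$v\in A_{ij}\cap A_{i'j}$. The number of such variables is at most
\[
\sum_{i<i'}\sum_j|A_{ij}\cap A_{i'j}|
\le\binom{k+1}{2}\frac{k|V_0|}{2k^3}\le\frac{|V_0|}{2}.
\]
So at least $\eta n/2$ variables are $i$-light for some $i$. One value of $i$
accounts for at least $\eta n/(2(k+1))=2\rho n$ of them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{array-lem}]
Fix the index $i$ given by Lemma~\ref{light-lem}. Call a block of $\cP_i$
\emph{rich} if it contains at least $\rho\Delta$ variables that are $i$-light.
The other blocks of $\cP_i$ together contain at most $\rho n$ such variables.
Hence there are at least $\rho n/\Delta$ rich blocks.

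Let $B$ be a rich block. Say that two $i$-light variables of $B$ are
\emph{related} if their traces intersect, or if they lie in a common block of
a partition other than $\cP_i$. Since $k\ge1$, each is related to itself. Let
$v$ be one of them. Its trace has at most $k$ elements, none heavy for $B$, so
at most $k\theta\Delta$ variables are related to $v$ in the first way. It lies
in $k$ blocks other than $B$, so by Lemma~\ref{mix-lem} at most
$k\theta\Delta$ variables are related to $v$ in the second way. The total is
at most $2k\theta\Delta=\rho\Delta/M$. We can therefore choose greedily $M$
variables in $B$ that are $i$-light and pairwise unrelated. Split them into
$p$ groups of size $2p4^p$.

Now choose the colours $\chi(j)$ independently and uniformly. Say that a
variable $v$ in group $c$ is \emph{hidden} if no $j\in\tr(v)$ has colour $c$.
Since $p\ge2$ and $k\le p^2$, this has probability at least
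\[
(1-1/p)^k\ge4^{-k/p}\ge4^{-p}.
\]
Within one rich block these events are independent, because the traces are
disjoint. The probability that some group of the block has no hidden variable
is thus at most
\[
p\,(1-4^{-p})^{2p4^p}\le p\,e^{-2p}\le1/2 .
\]
By averaging, there is a colouring for which at least $\rho n/(2\Delta)$ rich
blocks have a hidden variable in every group. Fix such a colouring. From each
of these blocks form a row, whose entry in column $c$ is a hidden variable of
group $c$. The rows are disjoint, since they lie in different blocks of
$\cP_i$.

Say that two rows \emph{conflict} if some block meets both. Such a block is
not in $\cP_i$. A row has $p$ entries, each lying in $k$ blocks outside
$\cP_i$, so it conflicts with at most $pk(\Delta-1)\le pk\Delta-1$ other rows.
A greedy choice yields at least
\[
\frac{\rho n}{2\Delta}\cdot\frac1{pk\Delta}\ge\frac{\theta n}{\Delta^2}
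\ge\frac n{\Delta^3}
\]
rows with no conflicts. Keep $L$ of them as the array, and let
$B_1,\dots,B_L$ be their blocks in $\cP_i$.

The block $B_\ell$ meets the array exactly in row $\ell$, and the remaining
blocks of $\cP_i$ miss the array. A block outside $\cP_i$ meets at most one
row, as there are no conflicts. It meets that row in at most one variable, as
the entries of a row are unrelated. So the array is clean. Finally, all its
entries are hidden, which means that $X_j$ is disjoint from column $\chi(j)$
for every $j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{clean-lem}]
By the triangle inequality, it suffices to prove the bound after fixing the
variables outside the array to arbitrary values in $D$. Let $y_{\ell c}$ be
the variable in row $\ell$ and column $c$, and let $y_c\in D^L$ denote column
$c$. Because the array is clean, $\Phi$ now has the form
\[
P(y)+\sum_{c=1}^ph_c(y_c),\qquad\text{where }
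P(y)=\sum_{\ell=1}^L\sigma_\ell\prod_{c=1}^py_{\ell c}
\]
and each $h_c$ is affine. The coefficient $\sigma_\ell$ is a product of
elements of $D$, so it is nonzero. Put $G_c=R_c\cdot\psi(h_{c+1}(y_{c+1}))$,
with indices modulo $p$. As $p\ge2$, this function does not depend on $y_c$.
Moreover $\psi(\Phi)R=\psi(P)\prod_cG_c$. By Lemma~\ref{bns-lem} and the
independence of the rows,
\[
\big|\E_y[\psi(\Phi)R]\big|^{2^p}
\le\prod_{\ell=1}^L\E\bigg[\psi\Big(\sigma_\ell\prod_{c=1}^p
(y^0_{\ell c}-y^1_{\ell c})\Big)\bigg].
\]

The product of the $p$ differences in row $\ell$ is nonzero with probability
$\beta=(1-\frac1{Q-1})^p$. Its distribution is invariant under multiplication
by any element of $D$, so conditioned on being nonzero it is uniform on $D$.
The average of $\psi$ over $D$ is $-1/(Q-1)$. Each factor on the right is
therefore equal to $1-\beta-\beta/(Q-1)$. This number is at most $1-\beta$,
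and it is nonnegative because $\beta\le(Q-2)/(Q-1)$. The right side is at most
$(1-\beta)^L$, and the lemma follows.
\end{proof}

\end{document}
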